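\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Oka}{\mathcal{V}_{\mathrm{Oka}}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}

\begin{document}
\title[Calabi--Yau complete intersections with the Oka property]
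{Calabi--Yau complete intersections\\ with the Oka property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every family of Calabi--Yau complete intersections of dimension $n\ge2$ in a complex projective space contains a set of Oka manifolds of positive Lebesgue measure. In particular, there are smooth quintic threefolds which enjoy the parametric Oka property and are holomorphic images of $\C^3$. The examples lie near a reducible complete intersection whose smallest stratum is an elliptic curve, and the proportion of Oka manifolds tends to one as we approach it.
\end{abstract}
\maketitle

\section{Oka manifolds with trivial canonical bundle}
\label{sec:intro}

We prove in this paper that there exist smooth quintic threefolds which are Oka manifolds. More generally, in every family of Calabi--Yau complete intersections in a projective space, the Oka manifolds fill a set of positive Lebesgue measure. (The precise statement is Theorem \ref{th:main}.) Each of these manifolds is the image of a holomorphic map from the Euclidean space of the same dimension.

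A complex manifold $Y$ is \emph{Oka} if every holomorphic map to $Y$ from a neighborhood of a compact convex set $K$ in a Euclidean space is a uniform limit on $K$ of entire maps. Forstneri\v c \cite{F-Oka} proved that this is equivalent to the \emph{parametric Oka property} (POP): continuous families of maps from a Stein space $S$ to $Y$ can be deformed to families of holomorphic maps, with approximation and interpolation. In particular, $\cO(S,Y)\hookrightarrow\cC(S,Y)$ is then a weak homotopy equivalence. A basic source of examples is his invariance theorem \cite{F-Inv}, by which POP passes from the base to the total space of a subelliptic Serre fibration or of a fiber bundle with Oka fiber.

Once the various Oka properties are known to agree, the main problem is to find out which manifolds have them. For a smooth complete intersection there are three cases. If the canonical bundle is positive, the manifold is not Oka, by Kobayashi and Ochiai \cite{KO}. If it is negative, the manifold is Oka, by a recent theorem of An, Du, Guo, Wang and Xie \cite[Theorem 1.10]{ADGWX}. There remains the Calabi--Yau case, where the canonical bundle is trivial. In dimension two, Buzzard and Lu \cite{BL} showed that elliptic and Kummer K3 surfaces are dominable by $\C^2$, Xie and Zhao \cite{XZ} proved that the periods of Oka K3 surfaces are dense, and a preprint of OpenAI \cite{OAI} proves that all K3 surfaces are Oka.

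A Calabi--Yau complete intersection of dimension at least three is not covered by rational curves and has finite automorphism group. Its Picard group is $\Z$, so it has no fibration to which the invariance theorem could be applied. A conjecture of Kobayashi \cite{Kob} predicts that it is not measure hyperbolic, and Voisin \cite{Voisin} proved the analogous statement for a pseudovolume form defined by correspondences. To our knowledge, no smooth quintic threefold has been known to be Oka, or even to admit a holomorphic map from $\C^3$ of rank three at some point.

Fix integers $n\ge2$, $r\ge1$ and $d_1,\dots,d_r\ge2$ such that
\[
 d_1+\dots+d_r=N+1,\qquad N=n+r.
\]
Let $\cV=\bigoplus_{j=1}^r H^0(\P^N,\cO(d_j))$, with a Euclidean norm and Lebesgue measure $|\cdot|$. Let $\Oka\subset\cV$ consist of the $r$-tuples which define a smooth complete intersection with the Oka property. This is a $G_\delta$ set \cite{Lar}.

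\begin{definition}
\label{def:deg}
A point $P=(P_1,\dots,P_r)\in\cV$ is an \emph{elliptic degeneration} if there are forms $s_1,\dots,s_m$ of degrees $e_i\ge1$, where $m=N-1$, and a partition of $\{1,\dots,m\}$ into \emph{blocks} $I_1,\dots,I_r$, such that $P_j=\prod_{i\in I_j}s_i$ and the hypersurfaces $D_i=\{s_i=0\}$ are smooth and intersect transversely.
\end{definition}

By adjunction, $E=D_1\cap\dots\cap D_m$ is then an elliptic curve. Elliptic degenerations always exist. If some $d_j\ge3$, let one $s_i$ be a general cubic form and the others general linear forms. If all $d_j=2$, use two quadratic forms instead of the cubic one. For quintic threefolds, $P$ defines the union of two hyperplanes and a cubic in $\P^4$.

\begin{theorem}
\label{th:main}
Every elliptic degeneration $P$ is a point of density of $\Oka$. That is, if $B(P,t)\subset\cV$ is the ball of radius $t$ about $P$, then
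\[
 \lim_{t\to0}\frac{|\Oka\cap B(P,t)|}{|B(P,t)|}=1.
\]
\end{theorem}

\begin{corollary}
\label{cor:main}
Let $n\ge2$.
\begin{itemize}
\item[(i)] Every family of $n$-dimensional Calabi--Yau complete intersections in a projective space contains a set of positive measure of manifolds $X$ which enjoy {\rm POP}, are elliptic in the sense of Gromov, and admit a surjective holomorphic map $\C^n\to X$. Their Kobayashi pseudodistance and Kobayashi--Eisenman pseudovolume vanish identically.
\item[(ii)] There is a smooth Oka hypersurface of degree $d$ in $\P^{n+1}$ if and only if $d\le n+2$.
\end{itemize}
\end{corollary}

\begin{proof}
An Oka manifold enjoys POP \cite{F-Oka}, and it is elliptic if it is projective \cite{FL}. If it is connected and of dimension $n$, it is the image of a holomorphic map from $\C^n$ having a regular point in every fiber \cite{F-surj}. This gives (i). For (ii), add the results of \cite{KO} and \cite{ADGWX} quoted above.
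\end{proof}

The proof of Theorem \ref{th:main} rests on the local characterization of Oka manifolds in \cite{ADGWX}, which develops the method of \cite{OAI}. The use of transverse families of entire curves, and of discs to propagate their effect, comes from these two papers; we recall what is needed in Sec.\ \ref{sec:LAP}. Our task is to find such families on a manifold $X$ near $P$. We show that the part of $X$ near $E$ is close, in $n$ different ways, to a tube in a quotient of $(\C^*)^n$ by a translation. The holomorphic volume form attaches a rotation vector to each of these structures. When this vector is Diophantine, the structure can be linearized by Arnol'd's method \cite{A1,A2}, and a family of entire curves results (Secs.\ \ref{sec:KAM} and \ref{sec:neck}). Linearized neighborhoods of elliptic curves were used earlier by Koike and Uehara \cite{KU} to construct K3 surfaces. In Sec.\ \ref{sec:proof} a maximum principle on the strata of $\{P=0\}$ carries the conclusion to all of $X$.

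\begin{remark}
We do not prove that every smooth Calabi--Yau complete intersection is Oka, nor that $\Oka$ has interior points when $n\ge3$. The arithmetic condition is used only in Proposition \ref{prop:KAM}. Having positive measure, $\Oka$ is not contained in a countable union of proper subvarieties of $\cV$, so it includes members which are very general in the sense of algebraic geometry.
\qed\end{remark}

\section{Local Approximation Property}
\label{sec:LAP}

In this section $Y$ is a complex manifold of dimension $n$. We write $\Delta_R=\{\zeta\in\C\colon|\zeta|<R\}$ and $\Delta=\Delta_1$.

\begin{definition}[{\cite[Definition 1.2]{ADGWX}}]
\label{def:LAP}
$Y$ has the \emph{Local Approximation Property} (LAP) at $x\in Y$ if there are a neighborhood $V$ of $x$, numbers $R_0>0$ and $R_\nu\to\infty$, and holomorphic maps
\[
 h_{j,\nu}\colon V\times\Delta_{R_\nu}\to Y,\qquad h_{j,\nu}(y,0)=y\qquad(j=1,\dots,n),
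\]
converging locally uniformly on $V\times\Delta_{R_0}$ to maps $h_j$ whose velocities $\partial_\zeta h_j(x,0)$ form a basis of $T_xY$. The open set of all such points $x$ is denoted by $G(Y)$.
\end{definition}

In particular, $x\in G(Y)$ if there are $n$ holomorphic maps $h_j\colon V\times\C\to Y$ with $h_j(y,0)=y$ and with independent velocities at $x$.

\begin{theorem}[{\cite[Theorem 1.3]{ADGWX}}]
\label{th:LAP}
$Y$ is an Oka manifold if and only if $G(Y)=Y$.
\end{theorem}

We shall also need the following property of $G(Y)$. Its proof follows the methods of \cite{OAI,ADGWX} and is included in order to have the exact statement available.

\begin{proposition}
\label{prop:disc}
Let $u$ be a holomorphic map from a neighborhood of $\overline\Delta$ to $Y$. If $u(b\Delta)\subset G(Y)$, then $u(0)\in G(Y)$.
\end{proposition}

Let $K\subset\C$ be compact, $Q$ a closed polydisc (possibly a point), and $g$ a holomorphic map to $Y$ defined near $K\times Q$. A \emph{chart spray} over $g$ is a holomorphic map $F$ to $Y$, defined near $K\times Q\times W$ for a closed polydisc $W\subset\C^n$ centered at $0$, such that $F(z,0)=g(z)$ and $F(z,\cdotp)$ is injective for every $z$. Chart sprays exist because $g^*TY$ is trivial \cite[Lemma 2.3]{ADGWX}. The next lemma is a standard form of the gluing of sprays; see \cite[Lemmas 2.4 and 2.5]{ADGWX}.

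\begin{lemma}
\label{lem:glue}
Let $A,B\subset\C$ be compact sets with $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$, and let $F$ be a chart spray defined near $A\times Q\times W$. Let $F_k$ be holomorphic maps to $Y$, defined near $B\times Q\times W$, which converge to $F$ uniformly on $(A\cap B)\times Q\times W$. For large $k$ there are holomorphic maps $a_k$ near $A\times Q$ and $b_k$ near $B\times Q$, tending uniformly to zero on these sets, such that
\[
 F(z,a_k(z))=F_k(z,b_k(z))\quad\text{near }(A\cap B)\times Q.
\]
\end{lemma}

\begin{proof}
For $w\in\frac12W$ write $F_k(z,w)=F(z,w+c_k(z,w))$ over $(A\cap B)\times Q$. Then $c_k$ and $\partial_wc_k$ tend to zero for $w\in\frac14W$. Replace $A,B,Q$ by thin open neighborhoods, depending on $k$, on which this remains true. A fixed cut-off function and the Cauchy--Green operator in the first variable split every bounded holomorphic map $e$ on $(A\cap B)\times Q$ as $e=R_Ae-R_Be$. Here $R_Ae$ and $R_Be$ are holomorphic on $A\times Q$ and $B\times Q$, and the linear operators $R_A,R_B$ are bounded in the sup norm independently of $k$. For large $k$ the map $e\mapsto c_k(\cdotp,R_Be)$ is a contraction of a small ball. Its fixed point $e_k$ tends to zero, and we take $a_k=R_Ae_k$, $b_k=R_Be_k$.
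\end{proof}

Compact sets $D\subset D'$ in $\C$ form a \emph{special pair} if a homeomorphism of $D'$ onto $[0,2]\times[0,1]$ maps $D$ onto $[0,1]^2$.

\begin{lemma}[{cf.\ \cite[Lemma 3.2]{ADGWX}}]
\label{lem:local}
Every $x\in G(Y)$ has an open neighborhood $U$ with the following property. For any special pair $D\subset D'$ and closed polydisc $Q$, every holomorphic map to $U$ defined near $D\times Q$ is a uniform limit on $D\times Q$ of holomorphic maps to $Y$ defined near $D'\times Q$.
\end{lemma}

\begin{proof}
Call such limits \emph{approximable}. In the notation of Def.\ \ref{def:LAP}, the map
\[
 (\zeta_1,\dots,\zeta_n)\mapsto h_n(\cdots h_2(h_1(x,\zeta_1),\zeta_2)\cdots,\zeta_n)
\]
takes a small polydisc biholomorphically onto a neighborhood $U$ of $x$, and all partial compositions have values in $V$. Constant maps are approximable. Hence it suffices to show that $h_j(g,\phi)$ is approximable whenever $g$ is approximable, $g(D\times Q)\subset V$, and $\phi$ is a holomorphic function near $D\times Q$ with $|\phi|<R_0$. By passing to a limit we may assume that $g$ is holomorphic near $D'\times Q$.

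Let $\xi\colon D'\to[0,2]$ be the first component of the homeomorphism. Put $A=\{\xi\ge1+\eta\}$ and $B=\{\xi\le1+2\eta\}$, where $\eta>0$ is so small that $g(B\times Q)\subset V$. Take a chart spray $F$ over $g$ with $F(B\times Q\times W)\subset V$. The disjoint closed discs $D$ and $A\cap B$ have polynomially convex union. Thus there are polynomials $\phi_k$ tending to $\phi$ on $D\times Q$ and to $0$ on $(A\cap B)\times Q$. Choose $\nu_k\to\infty$ with $R_{\nu_k}>\max_{B\times Q}|\phi_k|$, and set $F_k=h_{j,\nu_k}(F,\phi_k)$. These maps converge to $F$ over $(A\cap B)\times Q$ and to $h_j(F,\phi)$ over $D\times Q$. Lemma \ref{lem:glue} provides the required approximants.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
Divide $b\Delta$ into at least two closed arcs $\Gamma_l$ such that each $u(\Gamma_l)$ lies in a set $U_l$ as in Lemma \ref{lem:local}. We claim that a holomorphic map $u'$ near $\overline\Delta\times Q$ with $u'(\Gamma_l\times Q)\subset U_l$ for all $l$ can be approximated on $\overline\Delta\times Q$ by maps holomorphic near $\overline\Delta_R\times Q$, for every $R>1$.

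Let $K$ be the union of $\overline\Delta$ and the radial segments joining the endpoints of the arcs to $b\Delta_R$. By Mergelyan's theorem, the radial retraction $K\to\overline\Delta$ is approximated by a polynomial $\chi$. The map $g(\zeta,w)=u'(\chi(\zeta),w)$ is holomorphic near $K\times Q$ and close to $u'$ on $\overline\Delta\times Q$. Over $\Gamma_l$ and the two adjacent segments it has values in $U_l$. Write $\Gamma_l=\{e^{\I\alpha}\colon\alpha_l\le\alpha\le\alpha_{l+1}\}$, and for small $\eta>0$ put
\[
 B_l(\eta)=\{e^{\xi+\I\alpha}\colon\eta\le\xi\le\log R,\ \ \alpha_l+\eta\le\alpha\le\alpha_{l+1}-\eta\}.
\]
Let $B=\bigcup_lB_l(\eta)$, and let $A$ be the closure of $\overline\Delta_R\setminus\bigcup_lB_l(2\eta)$. Then $A\cap B_l(\eta)\subset B_l(\eta)$ is a special pair. If $\eta$ and $W$ are small, there is a chart spray $F$ over $g$ near $A\times Q\times W$ which maps $(A\cap B_l(\eta))\times Q\times W$ into $U_l$ for each $l$. Lemma \ref{lem:local}, applied with the polydisc $Q\times W$, gives maps $F_k$ as in Lemma \ref{lem:glue}. Gluing proves the claim.

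Now let $F$ be a chart spray over $u$. Choose small vectors $\epsilon_1,\dots,\epsilon_n\in\C^n$ such that the maps $u_j(\zeta,w)=F(\zeta,w+\zeta\epsilon_j)$ have independent $\zeta$-derivatives at $(0,0)$. If $Q\subset\C^n$ is a small polydisc about $0$, the claim shows that $u_j$ is a uniform limit on $\overline\Delta\times Q$ of maps $u_{j,\nu}$ holomorphic near $\overline\Delta_\nu\times Q$. For large $\nu$, the maps $u_{j,\nu}(0,\cdotp)$ have inverses $\omega_{j,\nu}$ on a fixed neighborhood of $u(0)$, and these converge to $F(0,\cdotp)^{-1}$. The maps $h_{j,\nu}(y,\zeta)=u_{j,\nu}(\zeta,\omega_{j,\nu}(y))$ satisfy Def.\ \ref{def:LAP}.
\end{proof}

\section{Linearization of volume preserving maps}
\label{sec:KAM}

Let $\T=\C^n/2\pi\I\Z^n$, with the standard holomorphic volume form $dw$ and the real torus $T=\{\Re w=0\}$. The bracket $\langle\cdot,\cdot\rangle$ denotes the bilinear scalar product. A vector $\tau\in\C^n$ is \emph{$\gamma$-Diophantine} if
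\[
 \dist\bigl(\langle a,\tau\rangle,2\pi\I\Z\bigr)\ge\gamma|a|^{-n}
 \quad\text{for all } a\in\Z^n\setminus\{0\}.
\]
Given $\tau$, consider the following tubes in $\T$:
\[
 U_\beta=\{|\Re w|<\beta\},\qquad
 \wh U_\beta=\{\dist(\Re w,[0,1]\cdot\Re\tau)<\beta\}.
\]
The next result is a variant of Arnol'd's theorems \cite{A1,A2}. The invariant volume form takes the place of the parameter which is usually needed to correct the rotation vector.

\begin{proposition}
\label{prop:KAM}
For $\beta,\gamma\in(0,1)$ there are $\epsilon_*,C>0$, depending only on $n,\beta,\gamma$, with the following property. Let $\tau$ be $\gamma$-Diophantine, let $u\colon U_\beta\to\C^n$ be holomorphic with $\epsilon=\sup|u|<\epsilon_*$, and let $\rho\in\cO(\wh U_\beta)$ satisfy $|\rho-1|<\frac14$. Assume that the map $\Psi(w)=w+\tau+u(w)$ preserves $\rho\,dw$ near $T$ and that
\begin{equation}
\label{eq:mean}
 \int_Tu\rho\,dw=0.
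\end{equation}
Then there is a holomorphic map $H\colon\wh U_{\beta/2}\to\wh U_\beta$ with $|H(w)-w|\le C\epsilon$ such that $\Psi(H(w))=H(w+\tau)$ on $U_{\beta/2}$.
\end{proposition}

\begin{proof}
We describe one step of an iteration. Suppose that the hypotheses hold with a width $b\in[\beta/2,\beta]$ in place of $\beta$, and with $|\rho-1|<\frac12$. Let $0<\delta\le\beta/12$, and assume that $\epsilon\delta^{-2n-2}$ is sufficiently small. The letter $C$ stands for constants depending only on $n,\beta,\gamma$.

The coefficients of $u=\sum_au_ae^{\langle a,w\rangle}$ satisfy $|u_a|\le\epsilon e^{-b|a|}$. Set
\[
 h(w)=\sum_{a\ne0}\frac{u_a\,e^{\langle a,w\rangle}}{e^{\langle a,\tau\rangle}-1},
 \qquad\text{so that}\qquad h(w+\tau)-h(w)=u(w)-u_0.
\]
With $M_a=\max\{1,|e^{\langle a,\tau\rangle}|\}$, the Diophantine condition gives $|e^{\langle a,\tau\rangle}-1|\ge C^{-1}|a|^{-n}M_a$, while $|e^{\langle a,w\rangle}|\le M_ae^{(b-\delta)|a|}$ on $\wh U_{b-\delta}$. Therefore
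\begin{equation}
\label{eq:h}
 |h|\le C\epsilon\delta^{-2n}\ \text{ on }\wh U_{b-\delta},\qquad
 |Dh|\le C\epsilon\delta^{-2n-1}\ \text{ on }\wh U_{b-2\delta}.
\end{equation}

We next estimate $u_0$. The functional $\mu(F)=\int_TF\rho\,dw\big/\int_T\rho\,dw$ satisfies $|\mu(F)|\le3\sup_T|F|$. Since $\Psi$ preserves $\rho\,dw$ and $\Psi|_T$ is homotopic to the inclusion in $\wh U_{b-\delta}$, Stokes' theorem gives $\mu(h\circ\Psi)=\mu(h)$. Together with $\mu(u)=0$ this yields
\[
 u_0=\mu\bigl(h-h(\cdotp+\tau)\bigr)=\mu\bigl(h\circ\Psi-h(\cdotp+\tau)\bigr),
 \qquad |u_0|\le C\epsilon^2\delta^{-2n-1}.
\]

Let $H(w)=w+h(w)$. We seek $\Psi'(w)=w+\tau+u'(w)$ on $U_{b-3\delta}$ with $H\circ\Psi'=\Psi\circ H$. This equation reads
\[
 u'(w)=h(w+\tau)-h(w+\tau+u'(w))+u(w+h(w))-u(w)+u_0.
\]
By \eqref{eq:h}, the right hand side is a contraction of the ball $|u'(w)|\le\delta$. Its fixed point is holomorphic in $w$ and satisfies
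\begin{equation}
\label{eq:quad}
 |u'|\le C\epsilon^2\delta^{-2n-1}.
\end{equation}
Define $\rho'$ on $\wh U_{b-3\delta}$ by $\rho'dw=H^*(\rho\,dw)$. Then $\sup|\rho'-1|\le\sup|\rho-1|+C\epsilon\delta^{-2n-1}$. By the identity principle, $\Psi$ preserves $\rho\,dw$ on $U_{b-\delta}$, so $\Psi'$ preserves $\rho'dw$ near $T$. Finally, we have $u'=u\circ H+h-h\circ\Psi'$. By Stokes' theorem, the integral of $(u\circ H)\rho'dw$ over $T$ equals the integral \eqref{eq:mean}, and that of $(h-h\circ\Psi')\rho'dw$ vanishes. Thus \eqref{eq:mean} holds for $u'$ and $\rho'$.

Repeat this step with $\delta_k=2^{-k}\beta/12$ for $k=0,1,\dots$. The widths decrease from $\beta$ to $\beta/2$. If $\epsilon_*$ is small, \eqref{eq:quad} shows that the errors $\epsilon_k$ decrease superexponentially and that $\sum_k\epsilon_k\delta_k^{-2n-2}\le C\epsilon$. The assumptions of the step are therefore always satisfied. By \eqref{eq:h}, the compositions $H_0\circ H_1\circ\dots\circ H_k$ converge uniformly on $\wh U_{\beta/2}$, and their limit has the stated properties.
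\end{proof}

\section{Entire curves near the elliptic stratum}
\label{sec:neck}

Fix an elliptic degeneration $P$. For $f\in\cV$ and $t\in\C$ let
\[
 X_{f,t}=\{P_j=tf_j,\ j=1,\dots,r\}\subset\P^N,\qquad X_0=\{P=0\}.
\]
We call $f$ \emph{transverse} if the hypersurfaces $D_i$ and $\{f_j=0\}$ are all smooth and intersect transversely. By Bertini's theorem this holds outside a proper algebraic subset of $\cV$.

Let $f$ be transverse and $p\in X_0$. The set $J=\{i\colon p\in D_i\}$ meets every block. In an affine chart, the functions $s_i$ and $f_j$ which vanish at $p$ are part of a coordinate system. After multiplying one $s_i$ in each block by a unit, we obtain coordinates $(x,y)$ centered at $p$, with $x=(x_i)_{i\in J}$, in which the $j$-th equation of $X_{f,t}$ is
\begin{equation}
\label{eq:normal}
 \prod_{i\in I_j\cap J}x_i=t\quad\text{if }f_j(p)\ne0,\qquad
 \prod_{i\in I_j\cap J}x_i=ty_j\quad\text{if }f_j(p)=0.
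\end{equation}
In the second case $y_j=f_j$ is one of the coordinates $y$. For $f'$ near $f$, the same formulas define coordinates on a fixed neighborhood of $p$. They depend continuously on $f'$ and put $X_{f',t}$ in the form \eqref{eq:normal}. In particular, $X_{f',t}$ is a smooth complete intersection for $f'$ near $f$ and small $t\ne0$.

The following theorem is the main step of the proof.

\begin{theorem}
\label{th:neck}
Let $f^0\in\cV$ be transverse. There are a closed ball $\cB$ of transverse points centered at $f^0$, constants $C,t_0>0$, and sets $\cB_{\gamma,t}\subset\cB$ for $0<\gamma<1$ and $0<|t|<t_0$, such that the following hold.
\begin{itemize}
\item[(a)] $|\cB\setminus\cB_{\gamma,t}|\le C\gamma^2$.
\item[(b)] Fix $\gamma$. Suppose that $t_\nu\to0$, $f^\nu\in\cB_{\gamma,t_\nu}$ and $f^\nu\to f$, and put $X_\nu=X_{f^\nu,t_\nu}$. There is a finite set $E_f\subset E$, depending only on $f$, such that if points $p_\nu\in X_\nu$ converge to a point of $E\setminus E_f$, then $p_\nu\in G(X_\nu)$ for all large $\nu$.
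\end{itemize}
\end{theorem}

\begin{proof}
We first construct the charts and the rotation vectors, and then prove (a) and (b).

\smallskip
\noindent\emph{Coordinates along $E$.}
Let $\ell=\deg E$, and let $\pi\colon\C^*\to E=\C^*/q^{\Z}$ be a uniformization with $|q|>1$. The function
\[
 \theta(z)=\prod_{k\ge0}(1-q^{-k}z)\prod_{k\ge1}(1-q^{-k}z^{-1})
\]
has simple zeros at the points of $q^\Z$ and satisfies $\theta(qz)=-qz\,\theta(z)$. Lift $\pi$ to a holomorphic map $\wt\pi\colon\C^*\to\C^{N+1}\setminus\{0\}$ by requiring that a fixed general linear form pull back to a product of $\ell$ functions $\theta(z/a)$. Then
\[
 \wt\pi(qz)=cz^\ell\,\wt\pi(z)\quad\text{for a constant }c\ne0.
\]
After rescaling $z$, we can choose $\kappa>1$ close to $1$ such that no $f^0_j\circ\wt\pi$ vanishes on the closure of $A_0=\{\kappa^{-1}<|z|<\kappa\}$. Put $A=\{\kappa^{-1}<|z|<\kappa|q|\}$. The set $\Sigma_j$ of zeros of $f_j^0\circ\wt\pi$ in $\overline A$ consists of $\ell d_j$ simple zeros, one for each zero of $f_j^0$ on $E$.

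Since $\C^*$ is Stein, there are holomorphic vector fields $\xi_1,\dots,\xi_m$ along $\wt\pi$ with $ds_i(\xi_k)=\delta_{ik}$. Applying the implicit function theorem to $\wt\pi+\sum_ky_k\xi_k$, we obtain a holomorphic map $\Phi(z,x)\in\C^{N+1}$, defined near $\overline A\times\{0\}\subset\C^*\times\C^m$, with
\[
 \Phi(z,0)=\wt\pi(z),\qquad s_i(\Phi(z,x))=x_i.
\]
The induced map $[\Phi]$ to $\P^N$ is a local biholomorphism along $\overline A\times\{0\}$. Write $f_j(z,x)=f_j(\Phi(z,x))$. For $a\in\Sigma_j$, small $x$ and $f$ near $f^0$, let $z_a(x,f)$ be the zero of $f_j(\cdotp,x)$ near $a$. All objects constructed below depend holomorphically on $f$ in a small ball about $f^0$, and all estimates are uniform in $f$. We let $\cB$ be a sufficiently small closed concentric ball.

\small\normalsize
\smallskip
\noindent\emph{Allocations.}
An \emph{allocation} $S$ is a partition of each $\Sigma_j$ into sets $S_i$ $(i\in I_j)$ with $\#S_i=\ell e_i$. Distinguish one index $i_j$ in each block, and let $I'$ be the set of the other $m-r=n-1$ indices. Given $S$, put
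\[
 \sigma_i(z,x)=\prod_{a\in S_i}\theta\bigl(z/z_a(x,f)\bigr)\quad(i\in I'),
\]
and define $\sigma_{i_j}$ by the identity $\prod_{i\in I_j}\sigma_i=f_j(z,x)$. These functions are holomorphic near $\overline A\times\{0\}$. On $\C^*\times\{0\}$ they satisfy
\begin{equation}
\label{eq:mult}
 \sigma_i(qz,0)=\lambda_i^{-1}(cz^\ell)^{e_i}\sigma_i(z,0),
\end{equation}
where $\prod_{i\in I_j}\lambda_i=1$ and
\begin{equation}
\label{eq:lambda}
 \lambda_i=c^{e_i}(-q)^{-\ell e_i}\prod_{a\in S_i}z_a(0,f)\qquad(i\in I').
\end{equation}

For small $v\in\C^m$, the equations $x_i=v_i\sigma_i(z,x)$ have a unique small solution $x(z,v)=O(|v|)$. Define
\[
 \Theta(z,v)=[\Phi(z,x(z,v))],\qquad g_j(v)=\prod_{i\in I_j}v_i.
\]
Then $P_j=g_j(v)f_j$ at $\Phi(z,x(z,v))$. Hence $\Theta$ maps the manifold
\[
 M_t=\{(z,v)\colon g_1(v)=\dots=g_r(v)=t\}
\]
to $X_{f,t}$ for every small $t\neq0$, as far as it is defined. Near a point $(z,0)$ at which no $f_j$ vanishes, $\Theta$ is a local biholomorphism to $\P^N$ and identifies $M_t$ with $X_{f,t}$.

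This applies in particular over $\overline A_0$ and $q\overline A_0$. Thus there is a unique holomorphic map $\Psi$ near $\overline A_0\times\{0\}$ with
\[
 \Theta\circ\Psi=\Theta,\qquad\Psi(z,0)=(qz,0).
\]
It preserves each hypersurface $\{v_i=0\}=\Theta^{-1}(D_i)$ and each function $g_j=(P_j/f_j)\circ\Theta$. To first order along $x=0$, it multiplies $x_i$ by $(cz^\ell)^{e_i}$. In view of \eqref{eq:mult}, it follows that
\begin{equation}
\label{eq:Psi}
 \Psi(z,v)=\bigl(qze^{u_0},\lambda_1v_1e^{u_1},\dots,\lambda_mv_me^{u_m}\bigr),\qquad u_i(z,v)=O(|v|).
\end{equation}

\smallskip
\noindent\emph{Rotation vectors.}
Since $\sum_ie_i=N+1$, there is a meromorphic $N$-form $\Lambda$ on $\P^N$ with divisor $-\sum_iD_i$. Its residue on $E$ is a nonzero holomorphic $1$-form, and hence a constant multiple of $dz/z$. After scaling $\Lambda$ we have
\[
 [\Phi]^*\Lambda=\varphi\,\frac{dz}z\wedge\bigwedge_i\frac{dx_i}{x_i},\qquad\varphi(z,0)=1.
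\]
Differentiating $x_i=v_i\sigma_i(z,x)$ gives
\[
 \Theta^*\Lambda=\rho\,\frac{dz}z\wedge\bigwedge_i\frac{dv_i}{v_i},\qquad
 \rho=\frac{\varphi}{\det(\delta_{ik}-v_i\,\partial\sigma_i/\partial x_k)}=1+O(|v|).
\]
Note that $\rho$ is holomorphic over all of $\overline A$, including the zeros of the $\sigma_i$.

On $M_t$ we use the coordinates
\[
 w=\bigl(w_0,(w_i)_{i\in I'}\bigr)=\bigl(\log z,(\log v_i)_{i\in I'}\bigr)\in\T.
\]
The map $\Psi$ preserves $\Theta^*\Lambda$ and the $g_j$, so its restriction to $M_t$ preserves $\rho\,dw$. By \eqref{eq:Psi} this restriction has the form
\[
 \Psi(w)=w+\tau^0(f)+u(w),\qquad\tau^0(f)=\bigl(\log q,(\log\lambda_i)_{i\in I'}\bigr),
\]
where $u=(u_0,(u_i)_{i\in I'})$. It is defined on $M_t\cap\{z\in A_0,\ \max_i|v_i|<\eta_0\}$, for a small fixed $\eta_0$, and this is a tube over a convex set. Define the \emph{rotation vector}
\begin{equation}
\label{eq:tau}
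 \tau=\tau^S(f,t)=\tau^0(f)+\int_{T'}u\rho\,dw\Big/\int_{T'}\rho\,dw,
\end{equation}
where $T'=\{\Re w=\mathrm{const}\}$ is any real torus in this tube. By Stokes' theorem the choice of $T'$ does not matter. Choosing $|z|=1$ and $|v_i|=|t|^{1/\#I_j}$ for $i\in I_j$, we see that $\tau^S(f,t)$ is holomorphic in $f$ and equals $\tau^0(f)+O(|t|^{1/m})$.

Fix an allocation $S^0$. For each $k\in I'$, with $k\in I_j$, let $S^k$ be obtained from $S^0$ by exchanging one point of $S^0_k$ with one point of $S^0_{i_j}$. This gives $n$ allocations in all. We let $\cB_{\gamma,t}$ be the set of $f\in\cB$ for which their $n$ rotation vectors are all $\gamma$-Diophantine.

\smallskip
\noindent\emph{Proof of {\rm(a)}.}
It suffices to treat one allocation. The map $f\mapsto(\log\lambda_i)_{i\in I'}$ is a submersion at $f^0$. Indeed, move the points $a\in\Sigma_j$ slightly to points $z_a$, keeping their product fixed. Then
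\[
 f_j^0(z,0)\prod_{a\in\Sigma_j}\theta(z/z_a)/\theta(z/a)
\]
is a section of $\cO_E(d_j)$. It extends to a form on $\P^N$, holomorphically in the $z_a$, because $E$ is a complete intersection. So the zeros belonging to the sets $S_i$ with $i\in I'$ can be moved freely, one zero in $S_{i_j}$ making up for them, and our assertion follows from \eqref{eq:lambda}.

Recall also that the first component of $\tau^0$ is a constant with positive real part. If $\cB$, $t_0$ and $c_0>0$ are small, then for every unit vector $e\in\R^n$ and $0<|t|<t_0$, one of the inequalities
\[
 |\Re\langle e,\tau\rangle|\ge c_0,\qquad\|d_f\langle e,\tau\rangle\|\ge c_0
\]
holds throughout a fixed neighborhood of $\cB$. Namely, the first holds when $e$ is close to $\pm(1,0,\dots,0)$, and the second holds otherwise.

We may assume that $\gamma<c_0$. Let $a\in\Z^n\setminus\{0\}$ and $e=a/|a|$. In the first case the Diophantine inequality for $a$ holds on all of $\cB$. In the second case, $\langle e,\tau\rangle$ is a uniformly bounded holomorphic submersion whose differential is bounded below. Hence, for each $k\in\Z$,
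\[
 \bigl|\{f\in\cB\colon|\langle a,\tau\rangle-2\pi\I k|<\gamma|a|^{-n}\}\bigr|\le C\gamma^2|a|^{-2n-2}.
\]
This set is empty for all but $O(|a|)$ integers $k$. As $\sum_{a\neq0}|a|^{-2n-1}$ converges, (a) follows.

\smallskip
\noindent\emph{Proof of {\rm(b)}.}
Suppose that $p_\nu\to\pi(z_*)$, where $1\le|z_*|\le|q|$ and no $f_j(\cdotp,0)$ vanishes at $z_*$. Consider one of the $n$ allocations $S$, and write $\tau_\nu=\tau^S(f^\nu,t_\nu)$. The objects $\Theta,\Psi,\rho$ are now those belonging to $(f^\nu,t_\nu)$. For large $\nu$, the point $p_\nu$ is the $\Theta$-image of a point of $M_{t_\nu}$ tending to $(z_*,0)$. Let $w^\nu\in\T$ be its coordinates, and put
\[
 b_\nu=\Re w^\nu-\frac{\log|z_*|}{\log|q|}\,\Re\tau_\nu\in\R^n,\qquad\beta=\tfrac12\log\kappa.
\]
The first component of $b_\nu$ tends to zero. Thus $b_\nu+U_\beta$ lies over $A_0$, and $b_\nu+\wh U_\beta$ lies over $A$. On the latter tube, each $|v_i|$ is comparable to its value at $w^\nu$, so $v\to0$ uniformly there. Consequently $\rho-1$ and $\Psi(w)-w-\tau_\nu$ tend uniformly to zero on the respective tubes. Condition \eqref{eq:mean} holds on the torus $b_\nu+T$ by \eqref{eq:tau}.

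For large $\nu$, Proposition \ref{prop:KAM} gives a map $H$ on $b_\nu+\wh U_{\beta/2}$, uniformly close to the identity, such that $F=\Theta\circ H$ satisfies
\[
 F(w+\tau_\nu)=\Theta(\Psi(H(w)))=F(w)\qquad(w\in b_\nu+U_{\beta/2}).
\]
By means of this relation, $F$ extends holomorphically to a map
\[
 F\colon\{w\in\T\colon\dist(\Re w,\,b_\nu+\R\cdot\Re\tau_\nu)<\beta/2\}\to X_\nu.
\]
Its domain is invariant under translation by $\zeta\Re\tau_\nu$ for all \emph{complex} $\zeta$. The map $F$ takes a point $w^\nu+o(1)$ to $p_\nu$ and is locally biholomorphic there. Using the local inverse, we obtain on a neighborhood $V$ of $p_\nu$ a family of entire curves
\[
 h^S\colon V\times\C\to X_\nu,\qquad h^S(y,\zeta)=F\bigl(F^{-1}(y)+\zeta\Re\tau_\nu\bigr),\qquad h^S(y,0)=y.
\]

It remains to compare the velocities of these $n$ families at $p_\nu$. We use the functions $\log z$ and $\log x_i$ $(i\in I')$, given by the local inverse of $[\Phi]$, which do not depend on $S$. We have
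\[
 \log x_i=w_i+\log\sigma_i(z,x(z,v)).
\]
The map $x(z,v)$ and its $w$-derivatives are $O(|v|)$, and $DH$ tends to the identity near $w^\nu$. Hence the velocity of $h^S$, divided by $\log|q|$, converges to
\[
 V^S=\Bigl(1,\ \Bigl(z_*\frac{\partial_z\sigma_i(z_*,0)}{\sigma_i(z_*,0)}+\frac{\log|\lambda_i|}{\log|q|}\Bigr)_{i\in I'}\Bigr),
\]
where $\sigma_i$ and $\lambda_i$ are taken at the limit $f$. The vectors $V^{S^k}$ and $V^{S^0}$ differ only in the component with index $k$. The difference is the value at $z_*$ of a meromorphic function on $\C^*$ which has poles at the two exchanged zeros, and so does not vanish identically. Therefore the $n$ vectors $V^S$ are linearly independent for all but finitely many $z_*$ in the annulus $1\le|z_*|\le|q|$. Let $E_f$ consist of the images of these exceptional points and of the zeros of the $f_j$ on $E$. If $\pi(z_*)\notin E_f$, the $n$ velocities are independent for large $\nu$, and $p_\nu\in G(X_\nu)$.
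\end{proof}

\section{Propagation along the strata}
\label{sec:proof}

We now prove Theorem \ref{th:main}. It is a consequence of Theorem \ref{th:neck} and the following result.

\begin{proposition}
\label{prop:all}
In the situation of Theorem \ref{th:neck}, for every $\gamma$ there is $t_\gamma>0$ such that $X_{f,t}$ is an Oka manifold whenever $0<|t|<t_\gamma$ and $f\in\cB_{\gamma,t}$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence as in Theorem \ref{th:neck} (b) for which all $X_\nu$ are smooth and none is Oka. By Theorem \ref{th:LAP}, the sets $Z_\nu=X_\nu\setminus G(X_\nu)$ are nonempty. Let $Z$ be the set of all accumulation points of sequences $p_\nu\in Z_\nu$. It is a nonempty compact subset of $X_0$, and $Z\cap E$ is finite by Theorem \ref{th:neck} (b). A compact set disjoint from $Z$ has a neighborhood which is disjoint from $Z_\nu$ for all large $\nu$. In view of Proposition \ref{prop:disc}, this has the following consequence.

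\begin{itemize}
\item[$(*)$] Let $p_\nu\in Z_\nu$ along a subsequence. There are no closed holomorphic discs in $X_\nu$, centered at $p_\nu$, whose boundaries accumulate only on a compact set disjoint from $Z$.
\end{itemize}

The variety $X_0$ is the union of the manifolds $D_J=\bigcap_{i\in J}D_i$, where $J\subset\{1,\dots,m\}$ meets every block. We show by descending induction on $\#J$ that $Z\cap D_J=\emptyset$, which is a contradiction. By the inductive hypothesis, $Z\cap D_J$ is disjoint from every $D_i$ with $i\notin J$. Thus the normal form \eqref{eq:normal} holds with this $J$ at every point of $Z\cap D_J$, and $D_J=\{x=0\}$ locally. Put $D_f=\{f_1\cdots f_r=0\}$, where $f=\lim f^\nu$.

\smallskip
\noindent\emph{Step 1: $Z\cap D_J\subset D_f$.}
Suppose not. We first find a point $p\in(Z\cap D_J)\setminus D_f$ and arbitrarily small holomorphic discs in $D_J$, centered at $p$, whose boundaries avoid $Z$. If $D_J=E$, this is clear because $Z\cap E$ is finite. Otherwise $\dim D_J\ge2$. Choose $i\notin J$ and consider the function
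\[
 \psi=\log\|\xi\|+\log|f_1(\xi)\cdots f_r(\xi)|-\frac{N+2}{e_i}\log|s_i(\xi)|
\]
of the homogeneous coordinates $\xi$. It is well defined and upper semicontinuous on $\P^N\setminus D_i$. It equals $-\infty$ on $D_f$ and is smooth and strongly plurisubharmonic elsewhere. Its maximum on the compact set $Z\cap D_J$ is therefore attained at a point $p\notin D_f$. Since $\dim D_J\ge2$, the zero set of the Levi polynomial of $\psi|_{D_J}$ at $p$ contains a smooth complex curve through $p$. On this curve $\psi>\psi(p)$ in a punctured neighborhood of $p$, and this gives the discs.

Write one such disc as $\zeta\mapsto(0,\Gamma(\zeta))$ in the coordinates \eqref{eq:normal}, with $\Gamma(0)=0$. Let $p_\nu\in Z_\nu$ tend to $p$ along a subsequence, and let $(x^\nu,y^\nu)$ be the coordinates of $p_\nu$ in the chart belonging to $f^\nu$. As $p\notin D_f$, the equations of $X_\nu$ do not involve $y$. The discs $\zeta\mapsto(x^\nu,y^\nu+\Gamma(\zeta))$ therefore lie in $X_\nu$. They are centered at $p_\nu$ and converge to the given disc, contrary to $(*)$.

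\smallskip
\noindent\emph{Step 2: $Z\cap D_J=\emptyset$.}
Suppose not, and choose $p\in Z\cap D_J$ at which the smallest possible number of the forms $f_j$ vanish. By Step 1, $f_j(p)=0$ for some $j$. After renumbering the coordinates, the $j$-th equation in \eqref{eq:normal} is
\[
 x_1\cdots x_k=t_\nu y_j,
\]
and the other equations do not involve $x_1,\dots,x_k,y_j$. For small $\eta\in(0,1)$, let $K\subset D_J$ be the annulus on which $\eta/2\le|y_j|\le\eta$ and all other coordinates vanish. Fewer of the forms $f_1,\dots,f_r$ vanish at a point of $K$ than at $p$, so $K\cap Z=\emptyset$.

Take $p_\nu=(x^\nu,y^\nu)\in Z_\nu$ tending to $p$ along a subsequence. For $i=1,\dots,k$ put $c_i=\max\{|x_i^\nu|,|t_\nu|^{1/k}\}$, and define
\[
 x_i(\zeta)=x_i^\nu+c_i\zeta,\qquad y_j(\zeta)=t_\nu^{-1}x_1(\zeta)\cdots x_k(\zeta).
\]
Keep the other coordinates equal to those of $p_\nu$. For large $\nu$ we have $|y_j(0)|<\eta$, whereas $|y_j(\zeta)|\ge1$ when $|\zeta|=2$. Hence the component $\Omega_\nu$ of $\{|y_j(\zeta)|<\eta\}$ containing $0$ lies in $\Delta_2$, and it is simply connected by the maximum principle. On $\Omega_\nu$ we have $|x_i(\zeta)|\le3c_i\to0$. So our formulas define a holomorphic map $\Omega_\nu\to X_\nu$ which takes $0$ to $p_\nu$, and $|y_j|$ tends to $\eta$ at the boundary of $\Omega_\nu$. Compose this map with a Riemann map $\Delta\to\Omega_\nu$ fixing $0$, and restrict it to a closed disc of radius close to $1$. We obtain discs in $X_\nu$, centered at $p_\nu$, whose boundaries accumulate only on $K$. This again contradicts $(*)$.
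\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\epsilon>0$. Almost every point of $\cV$ is transverse, so finitely many balls $\cB$ from Theorem \ref{th:neck} cover the unit ball of $\cV$ up to a set of measure less than $\epsilon$. By part (a) of that theorem we can fix $\gamma$ such that the corresponding sets $\cB\setminus\cB_{\gamma,t}$ have total measure less than $\epsilon$ for all small $t>0$. By Proposition \ref{prop:all}, if $t$ is small enough then $P-tf\in\Oka$ for every $f$ in the unit ball outside a set of measure $2\epsilon$. The affine map $f\mapsto P-tf$ takes the unit ball onto $B(P,t)$, and the theorem follows.
\end{proof}

\end{document}
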